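\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Nklt}{Nklt}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}

\begin{document}

\title[Sources in positive characteristic]{Sources of log canonical
centres and of Frobenius splittings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(X,\Delta)$ be a log canonical pair in positive characteristic.
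When $K_X+\Delta$ is $\Q$-linearly trivial over a base, we prove that
all maximal sequences of residues over a given point end in the same
function field. This extends Koll\'ar's theorem on sources of log
canonical centres to every characteristic and every dimension. When $X$
is projective and $-(K_X+\Delta)$ is nef, we prove that the non-klt
locus has at most two connected components, and we describe the
disconnected case. We use neither resolution of singularities nor the
minimal model program. As an application, the minimal split subvarieties
of a Frobenius splitting which are reached by regular flags are
birational to each other.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a normal projective variety over an algebraically closed
field $k$ of characteristic $p>0$. A Frobenius splitting of $X$
determines a log canonical pair $(X,\Delta)$ with
$K_X+\Delta\sim_\Q0$. Restricting the splitting to a compatibly split
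divisor amounts to taking a residue.

For the standard splittings of Lie theory, the outcome of this process
is known. The compatibly split subvarieties are the projected Richardson
varieties in the case of $G/P$, by Knutson, Lam and Speyer \cite{KLS},
and their generalisations in the case of reductive group embeddings, by
Perrin \cite{Pe}. In both cases every maximal sequence of residues ends
at a point. We show that for any splitting, and in fact for any log
Calabi--Yau pair, the end of such a sequence does not depend on the
choices made along the way.

In characteristic zero this is a theorem of Koll\'ar \cite{Ko}, who
calls the common end the \emph{source}. It rests on the description of
disconnected non-klt loci by Koll\'ar and Kov\'acs \cite{KoK}, and it is
a basic tool in the gluing of semi-log canonical varieties and in the
study of dual complexes \cite{KX,NX}. That description was extended to
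pairs with $-(K_X+\Delta)$ nef by Birkar \cite{Bi} and by Filipazzi and
Svaldi \cite{FS}, answering a conjecture of Hacon and Han \cite{HaH}.
All these proofs run a minimal model program. In positive
characteristic, the earlier results known to us concern surfaces, and
threefolds with $p>5$: see Posva \cite{Po} and Filipazzi and Waldron
\cite{FW}.

Let $\theta$ be a rational $m$-canonical form on a function field. Along
a divisorial valuation where $\theta$ has a pole of order $m$, it has a
residue, which is an $m$-canonical form on the residue field. Sources
are obtained by repeating this as long as possible (see Definition
\ref{def-source}). Our main result is the following.

\begin{thm}\label{thm-source}
Let $\pi:X\to T$ be a projective morphism of normal varieties with
$\pi_*\cO_X=\cO_T$. Let $(X,\Delta)$ be log canonical and let $\theta$
be a rational $m$-canonical form with $\dv\theta=-m\Delta$. For any
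point $\xi\in T$, any two sources of $\theta$ over $\xi$ are isomorphic
over $\kappa(\xi)$, by an isomorphism which matches their forms up to a
root of unity.
\end{thm}

Such a form exists locally on $T$ whenever $K_X+\Delta\sim_{\Q,T}0$. The
theorem therefore applies to projective log Calabi--Yau pairs, to
degenerations of Calabi--Yau varieties and, for $T=X$, to the log
canonical centres of any log canonical pair with rational coefficients.

Denote by $\Nklt(X,\Delta)$ the closure of the union of the centres of
the log canonical places.

\begin{thm}\label{thm-conn}
Let $(X,\Delta)$ be a projective log canonical pair with
$-(K_X+\Delta)$ nef. If $\Nklt(X,\Delta)$ has more than one connected
component, then $(X,\Delta)$ has exactly two log canonical places, and
there is a birational map $X\dashrightarrow Y\times\bP^1$ sending them
to $Y\times\{0\}$ and $Y\times\{\infty\}$.
\end{thm}

It follows that the dual complex of a log smooth pair with
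$-(K_X+\Delta)$ nef is a pseudomanifold, possibly with boundary
(Corollary \ref{cor-snc}). The application to Frobenius splittings is
Corollary \ref{cor-split}.

Both theorems come from one construction. To log canonical places
$v_1,\dots,v_s$ we attach a ring of sections $S$ in which they are cut
out by elements $x_1,\dots,x_s$. This ring need not be Noetherian, and
$X$ need not be split. We prove nevertheless that, at a suitable minimal
prime over $(x_1,\dots,x_s)$, the ring $S$ has a Frobenius splitting
compatible with all the $x_i$. There the $x_i$ are coordinates, and the
places can be compared as in a normal crossing divisor.

Rings of this kind were used by Brown, McKernan, Svaldi and Zong
\cite{BMSZ} to characterise toric varieties, and in K-stability to
compare two filtrations \cite{ABHX}. Our proof combines the Frobenius
proof of the Brian\c con--Skoda theorem, due to Hochster and Huneke
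\cite{HH}, with Berkovich's construction of multiplicative seminorms
\cite[Theorem 1.2.1]{Be}. It produces valuations which may not be
divisorial. We measure them with the log discrepancy defined by Canton
\cite{Ca}, following an observation of Cascini, Musta\c t\u a and
Schwede. Canton compares it with the usual one when log resolutions
exist. In Section \ref{sec-disc} we prove the comparison we need without
them. The use of the different there is close to Temkin's work
\cite{Te}.

\subsection*{Notation}

The field $k$ is algebraically closed of characteristic $p>0$, and $q$
stands for $p^e$. Varieties are integral. A function field is a finitely
generated extension of $k$. Unless stated otherwise, valuations are
real, trivial on $k$, and may be trivial. A nontrivial valuation of a
function field of transcendence degree $d$ is divisorial if its residue
field has transcendence degree $d-1$. It is then a positive multiple of
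the order along a prime divisor on a normal model, and its restriction
to a subfield containing $k$ is divisorial or trivial.

A pair $(X,\Delta)$ consists of a normal variety and an effective
$\R$-divisor with $K_X+\Delta$ $\R$-Cartier. It is log canonical if all
divisorial valuations centred on $X$ have nonnegative log discrepancy.
Its log canonical places are those with log discrepancy zero and value
group $\Z$. For a valuation $u$ centred on $X$ and a Cartier divisor
$D$, we write $u(D)$ for the value of a local equation of $D$, and we
extend this linearly. For $t=(t_1,\dots,t_j)$ we set
$dt=dt_1\wedge\dots\wedge dt_j$ and $\dlog t=dt/(t_1\cdots t_j)$.

\section{Log discrepancies}\label{sec-disc}

\subsection{Definition and first properties}

Let $F'\subset F$ be fields with a valuation $v$. Let $\alpha:F\to F'$
be a nonzero additive map with $\alpha(g^qf)=g\alpha(f)$ for $g\in F'$,
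where $q=q_\alpha$ may be $1$. Set
$$[\alpha]=\sup_{\alpha(f)\neq0}\Big(\frac{v(f)}{q}-v(\alpha(f))\Big)
\in\R\cup\{+\infty\}.$$

\begin{lemma}\label{lem-comp}
For two such maps $\alpha:F\to F'$ and $\beta:F'\to F''$, we have
$[\beta\alpha]=[\beta]+[\alpha]/q_\beta$.
\end{lemma}

\begin{proof}
The quantity to be maximised is
$$\frac1{q_\beta}\Big(\frac{v(f)}{q_\alpha}-v(\alpha f)\Big)
+\Big(\frac{v(\alpha f)}{q_\beta}-v(\beta\alpha f)\Big).$$
Replacing $f$ by $g^{q_\alpha}f$ leaves the first term unchanged and
makes $\alpha f$ an arbitrary nonzero element of $F'$.
\end{proof}

Let $F$ be a function field of transcendence degree $d$ and $\omega$ a
nonzero $d$-form. Set $\phi_\omega(f)=C(f\omega)/\omega$, where $C$ is
the Cartier operator. Explicitly, let $t$ be a $p$-basis of $F$, that
is, a separating transcendence basis. Then
$$\phi_{\dlog t}\Big(\sum_{0\le b_i<p}f_b^p\,t^b\Big)=f_0,
\qquad \phi_{g\omega}(f)=\phi_\omega(gf)/g.$$

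\begin{defn}
The log discrepancy of a valuation $v$ of $F$ with respect to $\omega$is $A_\omega(v)=\frac p{p-1}[\phi_\omega]$. For an $m$-canonical form
$\theta=g\omega^m$, we set $A_\theta(v)=A_\omega(v)+v(g)/m$.
\end{defn}

\begin{lemma}\label{lem-A}
1. We have $A_{g\omega}(v)=A_\omega(v)+v(g)$ and
$[\phi_\omega^e]=(1-1/q)A_\omega(v)$.

2. For a prime divisor $E$ on a normal model, we have
$A_\omega(\ord_E)=1+\ord_E\omega$.

3. For a valuation $v$ of a purely transcendental extension
$F(t_1,\dots,t_j)$, we have
$A_{\omega\wedge\dlog t}(v)\ge A_\omega(v|_F)$.
\end{lemma}

\begin{proof}
1. This follows from the formula for $\phi_{g\omega}$ and from Lemma
\ref{lem-comp}.

2. Let $t$ consist of a uniformiser and of lifts of a $p$-basis of
$k(E)$. The value of $\sum f_b^pt^b$ is the least value of its terms, so
$A_{\dlog t}(\ord_E)=0$. Now apply 1.

3. The map $\phi_{\omega\wedge\dlog t}$ restricts to $\phi_\omega$ on
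$F$.
\end{proof}

\subsection{Approximation by divisorial valuations}

\begin{prop}\label{prop-approx}
Let $v$ be a nontrivial valuation of $F$ with $A_\omega(v)<\infty$. Let
$\Phi\subset F^\times$ be finite and let $\varepsilon>0$. There is a
divisorial valuation $w$ with $A_\omega(w)<A_\omega(v)+\varepsilon$ and
$|w-v|<\varepsilon$ on $\Phi$. Given elements with algebraically
independent residues for $v$, we may require that they have the same
property for $w$.
\end{prop}

\begin{proof}
Let $j$ be the transcendence degree of the residue field of $v$. If
$j=d-1$, take $w=v$. Otherwise, by descending induction on $j$, it
suffices to find a nontrivial $w$ with the required properties whose
residue field has transcendence degree larger than $j$.

Choose $t_1,\dots,t_d$ such that $t_1,\dots,t_j$ include the given
elements and have independent residues, and $v(t_{j+1})>0$ with
$t_{j+1}\ne0$. Let $u$ be a $p$-basis and replace $t_i$ by
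$t_i+(\gamma g)^pu_i$, with $v(g)$ large and $\gamma\in k$ general. The
Jacobian matrix with respect to $u$ changes by
$(\gamma g)^p\,\mathrm{Id}$, so $t$ becomes a $p$-basis. We add the
elements $(\gamma g)^pu_i$ to $\Phi$. For $\varepsilon$ small, the last
assertion then holds as soon as $w$ agrees with $v$ on
$L=k(t_1,\dots,t_{d-1})$. Adding $\omega/dt$ to $\Phi$, we may also
assume $\omega=dt$. Write $\phi=\phi_\omega$, $y=t_d$ and $F_0=L(y)$.
Note that $t_{j+1}\in L$ and that $F/F_0$ is finite and separable.

\emph{The field $F_0$.} Extend $v|_{F_0}$ to $\overline L(y)$ and let
$\rho=\sup_{\alpha\in\overline L}v(y-\alpha)\in\R\cup\{+\infty\}$. For a
polynomial $f$, write $f(y+Y)=\sum f_b(y)Y^b$. For $r<\rho$ in
$\Q\,v(t_{j+1})$, define a valuation by
$$w_r(f)=\min_b\,(v(f_b)+br).$$
We have $w_r(y-\alpha)=\min(v(y-\alpha),r)$, so $w_r$ tends to $v$
pointwise as $r$ tends to $\rho$. If $v(y-\alpha)\ge r$, the same
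formula shows that $w_r$ is the Gauss valuation with centre $\alpha$ and
$w_r(y-\alpha)=r$. Its residue field on $F_0$ is therefore
transcendental over that of $L$.

By Lucas' congruences, $(\phi f)_b=\phi(f_{pb})$ for $f\in L[y]$. Hence
$w_r(\phi f)\ge w_r(f)/p-[\phi]$, where $[\phi]$ is computed for
$v|_{F_0}$. This extends to fractions because
$\phi(f/g)=\phi(fg^{p-1})/g$. Thus
$$A_\omega(w_r)\le A_\omega(v|_{F_0})\le A_\omega(v)<\infty.$$

\emph{The different.} Let $w$ be a nontrivial valuation of $F_0$ with
$A_\omega(w)<\infty$. For an extension $w'$ of $w$ to $F$, let
$\Tr_{w'}$ be the trace between the completions and set
$\delta(w')=-[\Tr_{w'}]\ge0$. We claim that
\begin{equation}\label{eq-diff}
A_\omega(w')=A_\omega(w)+\delta(w').
\end{equation}
The map $\phi$ extends continuously to the completion $\widehat F_0$. If
$(g_i)$ is a basis of $F/F_0$, so is $(g_i^p)$, and
$\phi(\sum a_ig_i^p)=\sum\phi(a_i)g_i$. Thus $\phi$ extends continuously
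to $F\otimes_{F_0}\widehat F_0$ and commutes with the trace. It
preserves each factor of this algebra, since idempotents are their own
$p$-th powers. So $\Tr_{w'}\phi=\phi\Tr_{w'}$, and Lemma \ref{lem-comp}
gives \eqref{eq-diff}.

\emph{The field $F$.} By weak approximation there is $f\in F$ with
$v(\Tr f)<v(f)+\delta(v)+\varepsilon$ and $v'(f)>v(\Tr f)$ for every
extension $v'\ne v$ of $v|_{F_0}$. The trace is the sum of the local
traces, so each $w_r$ has an extension $w'_r$ with
$$w'_r(f)+\delta(w'_r)\le w_r(\Tr f).$$
For $g\in F^\times$, the minimal polynomial of $g$ over $F_0$ shows that
$w'_r(g)$ stays bounded as $r$ tends to $\rho$. Along an ultrafilter,
the $w'_r$ therefore converge to an extension $v'$ of $v|_{F_0}$. We
have $v'(f)\le v(\Tr f)$, so $v'=v$. It follows that
$\lim\delta(w'_r)<\delta(v)+\varepsilon$. By \eqref{eq-diff}, a suitable
$w'_r$ has the required properties.
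\end{proof}

Let $(X,\Delta)$ be a pair, let $\eta$ be a nonzero rational form of top
degree and let $K_X=\dv\eta$. For a valuation $u$ centred on $X$, set
$$a(u)=A_\eta(u)-u(K_X+\Delta).$$
For $u$ divisorial, this is the usual log discrepancy of the pair.

\begin{cor}\label{cor-lc}
If $(X,\Delta)$ is log canonical, then $a(u)\ge0$ for every valuation
$u$ centred on $X$.
\end{cor}

\begin{proof}
We may assume that $u$ is nontrivial and $A_\eta(u)<\infty$. Let $x$ be
its centre and let $\Spec B$ be a neighbourhood of $x$ on which
$K_X+\Delta=\sum r_i\dv f_i$. Choose a family $t$ in $B$ lifting a
transcendence basis of $\kappa(x)$. For $b$ in a finite set of
generators of $B$, there is a monic polynomial $P_b$ over $k(t)$ with
$u(P_b(b))>0$. Approximate $u$ as in Proposition \ref{prop-approx} by
divisorial valuations $w$ which are trivial on $k(t)$ and satisfy
$w(P_b(b))>0$. They are nonnegative on $B$, so
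$A_\eta(w)\ge\sum r_iw(f_i)$. Pass to the limit.
\end{proof}

\section{Log canonical places as coordinates}\label{sec-coord}

In this section, $\pi:X\to T$ is projective with $T$ affine and
$\pi_*\cO_X=\cO_T$. The pair $(X,\Delta)$ is log canonical and
$-(K_X+\Delta)$ is $\pi$-nef. We fix log canonical places
$v_1,\dots,v_s$ having the same centre $\xi$ on $T$.

\subsection{The ring of sections}

Fix $\eta$ and $K_X=\dv\eta$. Choose an effective ample Cartier divisor
$H$ whose support contains the singular locus of $X$ and the supports of
$K_X$ and $\Delta$. Then $U=X\setminus H$ is smooth and affine. Let
$\Lambda$ be the group of Weil divisors supported on $H$. Let $F$ be
obtained from $k(X)$ by adjoining variables $x_1,\dots,x_s$ and one
variable $z_E$ for each component $E$ of $H$. Denote by $d$ its
transcendence degree over $k$. Each $D\in\Lambda$ gives a Laurent
monomial $z^D$. For a valuation $v$ of $F$, we extend $D\mapsto v(z^D)$
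linearly to $\Lambda_\R$.

\begin{defn}
The ring $S\subset F$ is spanned by the elements $fz^Dx^b$, with
$f\in k(X)^\times$, $D\in\Lambda$ and $b\in\Z^s$, such that
$$\dv f+D\ge0\qquad\text{and}\qquad v_i(f)+b_i\ge0\ \text{ for all }i.$$
We denote by $I$ the ideal $(x_1,\dots,x_s)$ of $S$.
\end{defn}

The ring $S$ is graded by $\Lambda\oplus\Z^s$. The ideal $x_iS$ is
prime. The localisation at it is the ring of the Gauss valuation
$\ord_{x_i}$, given by $fz^Dx^b\mapsto v_i(f)+b_i$. Set
$$\ell_i=A_\eta(v_i)-1,\qquad
\omega=z^{-K_X}x^{-\ell}\,\eta\wedge\dlog z\wedge\dlog x,\qquad
\phi=\phi_\omega.$$

\begin{lemma}\label{lem-S}
1. We have $\phi(S)\subset S$.

2. There is a nonzero $c\in S$ such that, for every nonzero $f\in S$, we
have $c\in\phi^e(fS)$ for all large $e$.

3. We may choose $c$ and a constant $C$ such that $c^j\in I^l$ implies
$l\le Cj$.
\end{lemma}

\begin{proof}
1. The element $\phi(fz^Dx^b)$ is zero unless $D-K_X=p(D'-K_X)$ and
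$b-\ell=p(b'-\ell)$ with $D'$ and $b'$ integral. In that case it is
$\phi_\eta(f)z^{D'}x^{b'}$. If $v_i(f)\ge-b_i$, then
$$v_i(\phi_\eta f)\ge-\frac{b_i}p-\Big(1-\frac1p\Big)(\ell_i+1)
>-b'_i-1.$$
The same computation applies to every prime divisor of $X$.

2. Start with $c=z^H\prod x_i^{v_i(H)+1}$. The ring
$S[1/c]=\cO(U)[z^{\pm1},x^{\pm1}]$ is smooth over $k$ and $\omega$
generates its canonical module. Smooth algebras are strongly
$F$-regular, so for $f\ne0$ some ideal $\phi^e(fS)$ with $e\ge1$
contains a power of $c$. Taking $f=1$ and replacing $c$ by a power, we
may assume $c\in\phi(S)$. Then $c^j\in\phi^e(fS)$ implies
$c^{\lceil j/p\rceil+1}\in\phi^{e+1}(fS)$. Hence $c^3$ has the required
property.

3. It suffices to treat the initial element $c$. The algebra
$\bigoplus_{j\ge0}H^0(X,jH)$ is normal and finitely generated. The
formula $\tilde v_i(f)=v_i(f)+j(v_i(H)+1)$, for $f$ of degree $j$,
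defines divisorial valuations of it. They are all centred at the vertex
over $\xi$. By the theorem of Izumi and Rees \cite{Re}, divisorial
valuations centred at the same point of a normal variety are linearly
comparable on its local ring. So $\sum_i\tilde v_i\le C'\tilde v_1$ for
some $C'$.

Assume $c^j\in I^l$. Then the element $1\in H^0(X,jH)$ is a sum of
elements $f$ with $\sum_i\tilde v_i(f)\ge l$. Therefore
$j(v_1(H)+1)=\tilde v_1(1)\ge l/C'$.
\end{proof}

The hypotheses on the pair enter through the next lemma.

\begin{lemma}\label{lem-ineq}
Let $v$ be a valuation of $F$ which is nonnegative on $S$, and let $u$
be its restriction to $k(X)$. Then
$$A_\omega(v)\ge a(u)+v(z^\Delta)+\sum_iv(x_i),$$
and all terms on the right are nonnegative.
\end{lemma}

\begin{proof}
Since $\cO(T)\subset S$, the valuation $u$ is centred on $X$, and
$a(u)\ge0$ by Corollary \ref{cor-lc}. On the $\R$-Cartier divisors in
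$\Lambda_\R$, consider the linear form
$$\lambda(D)=v(z^D)+\sum_iv_i(D)\,v(x_i)-u(D).$$
Let $D$ be Cartier and globally generated, and let $f$ be a section
generating it at the centre of $u$. Then $\lambda(D)$ is the value of
$fz^D\prod x_i^{v_i(D)}\in S$. Hence $\lambda$ is nonnegative on ample
$\Q$-divisors and, by continuity, on $-(K_X+\Delta)$. Since $a(v_i)=0$,
we have $v_i(K_X+\Delta)=\ell_i+1$. Lemma \ref{lem-A} now gives
\begin{align*}
A_\omega(v)&\ge a(u)+u(K_X+\Delta)-v(z^{K_X})-\sum\ell_iv(x_i)\\
&=a(u)+v(z^\Delta)+\sum v(x_i)-\lambda(K_X+\Delta).\qedhere
\end{align*}
\end{proof}

\subsection{Filtrations}

By a filtration we mean a map $\nu:S\to[0,\infty]$ with $\nu(0)=\infty$,
$\nu(1)=0$ and
$$\nu(f+g)\ge\min(\nu(f),\nu(g)),\quad \nu(fg)\ge\nu(f)+\nu(g),\quad
\nu(f^j)=j\nu(f)\ \ (j\ge1).$$
An element $g$ is called multiplicative if $\nu(g)<\infty$ and
$\nu(gf)=\nu(g)+\nu(f)$ for all $f$. If $\nu(g)<\infty$, the increasing
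limit
$$\nu_g(f)=\lim_N\big(\nu(g^Nf)-N\nu(g)\big)$$
is a filtration with $\nu_g\ge\nu$. The element $g$ and all
multiplicative elements of $\nu$ are multiplicative for $\nu_g$, and
their values are unchanged.

\begin{lemma}\label{lem-zorn}
Let $\nu$ be a filtration for which $c$ is multiplicative. Assume that
there is $l\in\R$ with
\begin{equation}\label{eq-star}
\nu(\phi^e(cf))\ge\nu(f)/q-l\qquad\text{for all }f\in S,\ e\ge1.
\end{equation}
Then there is a valuation $v$ of $F$ with $v\ge\nu$ on $S$ and
$A_\omega(v)\le l$.
\end{lemma}

\begin{proof}
Consider the filtrations above $\nu$ which satisfy \eqref{eq-star} and
for which $c$ is multiplicative with value $\nu(c)$. This set is stable
under suprema of chains. It is also stable under $\nu'\mapsto\nu'_g$,
because $\phi^e(cg^{qN}f)=g^N\phi^e(cf)$. Let $v$ be a maximal element.
Then every element of finite value is multiplicative for $v$.

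For $f\ne0$, Lemma \ref{lem-S} gives $c=\phi^e(cfh)$ for some $e$ and
$h\in S$. So $v(f)<\infty$ by \eqref{eq-star}. Thus $v$ extends to a
valuation of $F$, and \eqref{eq-star} extends to $F$. We get
$(1-1/q)A_\omega(v)\le l+v(c)/q$ for all $e$.
\end{proof}

\subsection{Existence of a local splitting}

Set $\psi(f)=\phi((x_1\cdots x_s)^{p-1}f)$, so that
$\psi^e(f)=\phi^e((x_1\cdots x_s)^{q-1}f)$. Consider the ideals
$$J_e=\psi^e(S)\qquad\text{and}\qquad\tau=\sum_{e\ge0}\phi^e(cS).$$
We have $\psi^e(I)\subset I$. Since $g\psi^e(f)=\psi^e(g^qf)$, it
follows that
\begin{equation}\label{eq-nil}
g^q\in I\quad\Longrightarrow\quad gJ_e\subset I.
\end{equation}

\begin{prop}\label{prop-key}
The ideal $\tau J_1$ is not contained in the radical of $I$.
\end{prop}

\begin{proof}
Assume that it is. Let $\nu_0(f)=\lim_j\ord_I(f^j)/j$. By Lemma
\ref{lem-S}, this is a filtration and $\nu_0(c)<\infty$. Set $g_0=c$ and
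$\nu_1=(\nu_0)_{g_0}$.

We construct a filtration $\nu$ which is at least $1/3$ on $\tau$ or on
some $J_{e_0}$. If $\nu_1\ge1/3$ on $\tau$, take $\nu=\nu_1$. Otherwise
choose $g_1\in\tau$ with $\nu_1(g_1)<1/3$ and set $\nu_2=(\nu_1)_{g_1}$.
If $\nu_2\ge1/3$ on $J_1$, take $\nu=\nu_2$. Otherwise choose
$g_2\in J_1$ with $\nu_2(g_2)<1/3$ and take $\nu=\nu_3=(\nu_2)_{g_2}$.
In this last case $g_1g_2$ is multiplicative with value less than $2/3$,
and it lies in the radical of $I$. By \eqref{eq-nil} we have
$g_1g_2J_{e_0}\subset I$ for some $e_0$, so $\nu\ge1/3$ on $J_{e_0}$. In
the first two cases set $e_0=1$. Let $\varepsilon=\min(1/3,p^{-e_0})$.

We claim that, for all $f\in S$ and $e\ge1$,
\begin{equation}\label{eq-gain}
\nu(\phi^e(cf))\ge\nu_0(f)/q-s+\varepsilon.
\end{equation}
We may assume $\nu_0(f)>0$. Let $0<t<\nu_0(f)$. For $Q=p^{e'}$ large, we
have $f^Q\in I^{\lceil tQ\rceil}$ and $c=\phi^{e'}(ch)$ with $h\in S$.
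Then $\phi^e(cf)=\phi^{e+e'}(chf^Q)$ is a sum of terms
$$x^{b'}\phi^{e+e'}(c\,x^{b}g),\qquad g\in S,\quad 0\le b_i<qQ,\quad
|b'|\ge\frac tq-\frac{|b|}{qQ}.$$
If $b_i<(1-p^{-e_0})qQ$ for some $i$, then $|b'|\ge t/q-s+p^{-e_0}$.
Otherwise $x^b$ is divisible by the $p^{e+e'-e_0}$-th power of
$(x_1\cdots x_s)^{p^{e_0}-1}$. The factor $\phi^{e+e'}(cx^bg)$ then lies
in $J_{e_0}$. It also lies in $\tau$, so its value is at least $1/3$,
while $|b'|\ge t/q-s$. In both cases the term has value at least
$t/q-s+\varepsilon$. This proves \eqref{eq-gain}.

Each $g_i$ used above is multiplicative for $\nu$, with value
$\nu_i(g_i)$. Applying \eqref{eq-gain} to $g_0^{qN}f$ and letting $N$
grow, we may therefore replace $\nu_0$ by $\nu_1$ on the right. In the
same way we may replace it by $\nu$. So $\nu$ satisfies \eqref{eq-star}
with $l=s-\varepsilon$. Lemma \ref{lem-zorn} gives a valuation $v$,
nonnegative on $S$, with $v(x_i)\ge1$ for all $i$ and $A_\omega(v)<s$.
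This contradicts Lemma \ref{lem-ineq}.
\end{proof}

By Proposition \ref{prop-key}, there is a minimal prime $\fp$ over $I$
which contains neither $\tau$ nor $J_1$. It is homogeneous. Let
$\cO=S_\fp$, with maximal ideal $\m$ and residue field $\kappa$. The
ring $\cO$ is stable under $\phi$, and $\psi(\cO)=\cO$.

\begin{prop}\label{prop-coord}
1. We have $\m=I\cO$. The completion of $\cO$ is
$\kappa[[x_1,\dots,x_s]]$, and $\cO$ embeds in it.

2. The field $\kappa$ is a function field of transcendence degree $d-s$.
If a family $y$ in $\cO$ lifts a $p$-basis of $\kappa$, then $(x,y)$ is
a $p$-basis of $F$.

3. Write $dx\wedge dy=\gamma\omega$. Then $\gamma^{p-1}$ is a unit of
$\cO$, and so is $z_E$ for every component $E$ of $\Delta$.
\end{prop}

\begin{proof}
1. By \eqref{eq-nil} applied in $\cO$, the ideal $I\cO$ is radical. It
is therefore equal to $\m$. A nontrivial homogeneous relation between
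the $x_i$ in $\operatorname{gr}_\m\cO$ would give
$x^b\in(x_1^{b_1+1},\dots,x_s^{b_s+1})$ for some $b$. For $q$ large we
would get $(x_1\cdots x_s)^{q-1}\in(x_1^q,\dots,x_s^q)$, and so
$\psi^e(\cO)\subset\m$. This is false, so $\operatorname{gr}_\m\cO$ is a
polynomial ring and the completion is as stated.

We have $\phi(\m^{p(j+s)})\subset\m^j$. Thus $\phi$ is continuous and
preserves $\bigcap_j\m^j$. If this intersection were nonzero, it would
contain $c$ by Lemma \ref{lem-S}, and then $\tau\cO=\cO$.

2. By 1, the $x_i$ and lifts of algebraically independent elements of
$\kappa$ are algebraically independent. So $\kappa$ has transcendence
degree at most $d-s$. The elements of a $p$-basis of $\kappa$ are
algebraically independent, so $y$ has at most $d-s$ members.

The subring $\cO^p[x,y]$ is dense in $\cO$. If $f\in\cO$ is orthogonal
to it for the $F^p$-bilinear form $(f,g)\mapsto\phi(fg)^p$, then
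$\phi(f\cO)=0$ by continuity, and so $f=0$. Hence $F=F^p[x,y]$. Since
$[F:F^p]=p^d$, the family $y$ has exactly $d-s$ members and $(x,y)$ is a
$p$-basis. The valuation $\ord_\m$ is then divisorial. Its residue field
is finitely generated, and so is the subfield $\kappa$.

3. Write $t=(x,y)$ and $\gamma^{p-1}=\sum h_b^pt^b$ with $0\le b_i<p$.
Since $\phi(f)=\phi_{dt}(\gamma^{p-1}f)$, we have
$h_b=\phi(\prod t_i^{p-1-b_i})\in\cO$. Thus $\gamma^{p-1}\in\cO$. By
Lemmas \ref{lem-A} and \ref{lem-ineq},
$$s-\ord_\m\gamma=A_\omega(\ord_\m)\ge\ord_\m(z^\Delta)+s.$$
So $\ord_\m\gamma=\ord_\m(z^\Delta)=0$.
\end{proof}

\subsection{Monomial valuations}

For $w\in\R_{\ge0}^s$, let $V_w$ be the restriction to $F$ of the
monomial valuation of $\kappa[[x]]$ with $V_w(x_i)=w_i$. Let $u_w$ be
its restriction to $k(X)$. For $f\in\cO$ nonzero, $V_w(f)$ is the
minimum of $w$ on the Newton polyhedron of $f$. This polyhedron can be
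read from any expansion of $f$ in monomials with unit coefficients. In
particular, for $f\in F^\times$, the function $w\mapsto V_w(f)$ is
continuous and piecewise linear with finitely many rational pieces. Let
$e_1,\dots,e_s$ be the standard basis of $\R^s$.

\begin{lemma}\label{lem-mono}
1. We have $V_{e_i}=\ord_{x_i}$ and $u_{e_i}=v_i$. The ring
$\cO/x_i\cO$ embeds in $\kappa[[x_j:j\ne i]]$.

2. If $w$ is rational and $u_w$ is nontrivial, then $u_w$ is a multiple
of a log canonical place of $(X,\Delta)$.
\end{lemma}

\begin{proof}
1. The ring $\cO/x_i\cO$ is a domain of transcendence degree $d-1$. Its
image in $\kappa[[x_j:j\ne i]]$ contains $d-1$ algebraically independent
elements, namely $y$ and the $x_j$. So the map is injective. Then
$V_{e_i}$ has centre $x_iS$ on $S$, and the first assertion follows.

2. The valuation $V_w$ is monomial with rational weights on $k(x,y)$,
over which $F$ is finite. So $V_w$ and $u_w$ are divisorial. The
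continuous extension of $\phi$ sends multiples of $x^b$ to multiples of
$x^{\lfloor b/p\rfloor}$. Hence $A_\omega(V_w)\le\sum w_i$, and Lemma
\ref{lem-ineq} gives $a(u_w)=0$.
\end{proof}

\section{Sources}

\subsection{Definition and first properties}

Let $\theta$ be a nonzero $m$-canonical form on a function field $L$. A
log canonical place of $(L,\theta)$ is a divisorial valuation $v$ with
value group $\Z$ and $A_\theta(v)=0$. Let $t_1$ be a uniformiser of $v$
and let $t_2,\dots,t_n$ lift a $p$-basis of the residue field. Then
$\theta=g(\dlog t)^m$ with $g$ a unit. The residue of $(L,\theta)$ at
$v$ is the residue field of $v$, with the Poincar\'e residue
$\bar g\,(\dlog(\bar t_2,\dots,\bar t_n))^m$.

For a function field with a form $(L,\sigma)$, we write
$$(L,\sigma)\langle j\rangle
=\big(L(t_1,\dots,t_j),\ \sigma\otimes(\dlog t)^m\big).$$

Let $\pi$, $\theta$ and $\xi$ be as in Theorem \ref{thm-source}. We may
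assume that $T$ is affine. Replacing $\theta$ by a power raises all
residues to the same power. So we assume from now on that $2(p-1)$
divides $m$. In particular signs play no role.

\begin{defn}\label{def-source}
1. A flag over $\xi$ is a sequence
$(L_0,\theta_0),\dots,(L_r,\theta_r)$ which starts with
$(k(X),\theta)$, in which each term is the residue of the previous one
at a log canonical place, and such that the composite valuation has
centre $\xi$ on $T$. In particular $\kappa(\xi)\subset L_r$.

2. The last term is called a source over $\xi$ if it has no log
canonical place which is trivial on $\kappa(\xi)$.
\end{defn}

We use local uniformisation for Abhyankar places, which holds in every
characteristic \cite[Theorem 1.1]{KK}. In the case we need, it reads as
follows. Let $V$ be a valuation of $k(X)$, trivial on $k$, with value
group $\Z^r$ and residue field of transcendence degree $\dim X-r$. Let a
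finite set of nonzero elements of its valuation ring be given. Then $V$
dominates the local ring of a smooth point of codimension $r$ on some
model, with regular parameters in which each given element is a unit
times a monomial.

\begin{lemma}\label{lem-flag}
Let $(L,\sigma)$ be the last term of a flag over $\xi$ of length
$r\ge1$.

1. There is a log canonical place of $(X,\Delta)$, with centre $\xi$ on
$T$, whose residue is $(L,\sigma)\langle r-1\rangle$.

2. We have $A_\sigma(v)\ge0$ for every divisorial valuation $v$ of $L$
which is trivial on $\kappa(\xi)$.
\end{lemma}

\begin{proof}
1. Let $V$ be the composite valuation. Lift the successive uniformisers
to $t_1,\dots,t_r\in k(X)$, and a $p$-basis of $L$ to a family $y$. Then
$\theta=g(\dlog t\wedge\dlog y)^m$, with $V(g)=0$ and
$\sigma=\bar g(\dlog\bar y)^m$. Apply local uniformisation to $t$, $y$,
$g$, generators of $\cO(T)$ and lifts of generators of $L$. We get a
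regular local ring with residue field $L$ and parameters
$\zeta_1,\dots,\zeta_r$, which dominates $\cO_{T,\xi}$.

The $V(t_i)$ form a basis of $\Z^r$. So the $V(\zeta_i)$ form a basis as
well, and the matrix of exponents of $t$ in $\zeta$ has determinant
$\pm1$. The elements $g$ and $y$ are units. Therefore
$\theta=gg'(\dlog\zeta\wedge\dlog y)^m$, where $g'$ is a unit with
residue $1$. The order of vanishing at the closed point is the required
place.

2. Apply the same argument to the flag extended by $v$. If
$A_\sigma(v)<0$, then $V(g)<0$. We use $g^{-1}$ in place of $g$, and
find that $g$ has a negative exponent in some $\zeta_i$. Then $\theta$
has a pole of order larger than $m$ along $\zeta_i=0$. This divisor is
centred on $T$, hence on $X$, contrary to log canonicity.
\end{proof}

\begin{lemma}\label{lem-cancel}
Let $(L,\sigma)$ and $(L',\sigma')$ be sources over $\xi$ given by flags
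of positive length.

1. The residue of $(L,\sigma)\langle j\rangle$ at a log canonical place
which is trivial on $\kappa(\xi)$ is isomorphic to
$(L,\sigma)\langle j-1\rangle$ over $L$.

2. If $(L,\sigma)\langle j\rangle$ and $(L',\sigma')\langle j'\rangle$
are isomorphic over $\kappa(\xi)$, then so are $(L,\sigma)$ and
$(L',\sigma')$.
\end{lemma}

\begin{proof}
1. Let $v$ be the place. By Lemma \ref{lem-A} we have
$A_\sigma(v|_L)\le0$. So $v$ is trivial on $L$, by Lemma \ref{lem-flag}
and the definition of a source. After a monomial change of variables we
have $v(t_2)=\dots=v(t_j)=0$. The residue form is then
$v(t_1)^m\,\sigma\otimes(\dlog(\bar t_2,\dots,\bar t_j))^m$. It is
nonzero, so $v(t_1)\ne0$ and $\bar t_2,\dots,\bar t_j$ are algebraically
independent over $L$. Thus $v$ is the place $t_1=0$ or $t_1=\infty$ over
$L(t_2,\dots,t_j)$.

2. Take the residues along the $j'$ variables of the second field. By 1
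we get $(L',\sigma')\simeq(L,\sigma)\langle j-j'\rangle$. Since
$(L',\sigma')$ is a source, we have $j=j'$.
\end{proof}

\subsection{Uniqueness of the source}

\begin{proof}[Proof of Theorem \ref{thm-source}]
If $(k(X),\theta)$ is itself a source over $\xi$, there is no other flag
over $\xi$. Otherwise let $(L,\sigma)$ and $(L',\sigma')$ be two
sources. Let $v_1$ and $v_2$ be the places given for them by Lemma
\ref{lem-flag}, and apply Section \ref{sec-coord} with $s=2$. Consider
on $F$ the form
$$\Theta=\theta\otimes(\dlog z\wedge\dlog x)^m.$$

Let $t$ be a uniformiser of $v_1$. The valuation $\ord_{x_1}$ is the
Gauss extension of $v_1$ in the variables $z$, $x_1/t$ and $x_2$.
Replacing $x_1$ by $x_1/t$ does not change $\Theta$. So the residue of
$(F,\Theta)$ at $\ord_{x_1}$ is $(L,\sigma)\langle j\rangle$ for some
$j$. In the same way, its residue at $\ord_{x_2}$ is
$(L',\sigma')\langle j'\rangle$ for some $j'$.

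Write $\theta=h\eta^m$. We have $\dv h=-m(K_X+\Delta)$ and
$v_i(h)=-m(\ell_i+1)$. So the element
$h'=hz^{m(K_X+\Delta)}\prod x_i^{m(\ell_i+1)}$ is a unit of $S$. With
the notation of Proposition \ref{prop-coord}, we get
$$\Theta=g\,(\dlog x_1\wedge\dlog x_2\wedge dy)^m,\qquad
g=h'z^{-m\Delta}\gamma^{-m}\in\cO^\times.$$
By Lemma \ref{lem-mono}, the ring $\cO/x_1\cO$ is a discrete valuation
ring with uniformiser $x_2$ and residue field $\kappa$. It contains
$\kappa(\xi)$. Indeed, $x_1S$ meets $\cO(T)$ in the prime of $\xi$, and
we may choose $\fp$ so that the other elements of $\cO(T)$ are units of
$\cO$, as we check below. Taking the residue along $x_1$ and then along
$x_2$ gives $(\kappa,\bar g\,(d\bar y)^m)$. The other order gives the
same result. By Lemma \ref{lem-cancel}, we obtain
$$(L,\sigma)\langle j-1\rangle\simeq(\kappa,\bar g\,(d\bar y)^m)
\simeq(L',\sigma')\langle j'-1\rangle,$$
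and then $(L,\sigma)\simeq(L',\sigma')$ over $\kappa(\xi)$.

To make this choice of $\fp$, replace $S$ by
$S\otimes_{\cO(T)}\cO_{T,\xi}$ throughout Section \ref{sec-coord}. This
ring is graded, and parts 1 and 2 of Lemma \ref{lem-S} pass to
localisations. The proof of part 3 takes place in the local ring of the
vertex over $\xi$, so it is unchanged. Lemma \ref{lem-ineq} holds a
fortiori, and the rest of that section applies word for word.
\end{proof}

\section{Connectedness}

\subsection{The non-klt locus}

We keep the notation of Section \ref{sec-coord}, with $T=\Spec k$. Let
$\cO'\subset\cO$ be the graded ring obtained from $S$ by inverting the
homogeneous elements outside $\fp$. Let $M\subset\Z^s$ be the lattice of
those $b$ for which $x^b$ has the same degree as a homogeneous unit of
$\cO'$.

\begin{lemma}\label{lem-M}
The valuation $u_w$ depends only on the restriction of $w$ to $M$. It is
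trivial if and only if this restriction is zero.
\end{lemma}

\begin{proof}
Let $f\in\fp$ be homogeneous. By Proposition \ref{prop-coord}, we have
$gf\in I$ for some $g\notin\fp$, which we may take homogeneous. So a
homogeneous element of $\cO'$ is either a unit or of the form
$\sum x_if_i$ with the $f_i$ homogeneous. Iterating, we expand it as a
series $\sum g_bx^b$ whose nonzero coefficients are homogeneous units.
The exponents lie in a coset of $M$ which depends only on the degree.

Every element of $k(X)^\times$ is a quotient of two homogeneous elements
of the same degree. This proves the first assertion, and shows that
$u_w$ is trivial if $w|_M=0$. Conversely, for $b\in M$, the quotient of
$x^b$ by a homogeneous unit of the same degree lies in $k(X)$ and has
value $\langle w,b\rangle$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-conn}]
Let $Z=\Nklt(X,\Delta)$ and let $v_1,\dots,v_s$ be distinct log
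canonical places. Let $\Sigma$ be the simplex with vertices
$e_1,\dots,e_s$ and let $\Sigma^\circ=\Sigma\setminus M^\perp$. The
vertices lie in $\Sigma^\circ$.

For a proper closed subset $Z'\subset X$, let $\mu_{Z'}(w)$ be the value
of $u_w$ on the ideal sheaf of $Z'$. It is positive exactly when the
centre of $u_w$ lies in $Z'$. Computing it with generating sections of
an ample twist shows that it is continuous and rationally piecewise
linear. By Lemma \ref{lem-mono}, the function $\mu_Z$ does not vanish at
any rational point of $\Sigma^\circ$. Rational points are dense in its
zero set, so it does not vanish on $\Sigma^\circ$. The connected
components of $Z$ thus partition $\Sigma^\circ$ into open subsets. In
particular, if $\Sigma^\circ$ is connected, the centres of the $v_i$ lie
in one component of $Z$.

Take $s=3$. If $M$ had rank at most one, two of the $e_i$ would be
positively proportional on $M$. By Lemma \ref{lem-M}, two of the $v_i$
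would then be equal. So $\Sigma\cap M^\perp$ is at most one point, and
$\Sigma^\circ$ is connected. It follows that $Z$ is connected as soon as
there are three log canonical places.

Assume that $Z$ is disconnected. There are then exactly two places, and
we take $s=2$. Since $\Sigma^\circ$ is disconnected, we have
$M=\Z(\alpha,-\beta)$ with $\alpha,\beta>0$. A coset of $M$ contains
finitely many points of $\Z_{\ge0}^2$, so the expansions in the proof of
Lemma \ref{lem-M} are finite. In degree zero they have a single term.
The degree zero part of $\cO'$ is therefore a field $L$.

Let $t\in k(X)$ be the quotient of $x_1^\alpha x_2^{-\beta}$ by a
homogeneous unit of the same degree. The finite expansions show that
$k(X)=L(t)$. Both $v_1$ and $v_2$ are trivial on $L$, and
$v_1(t)>0>v_2(t)$. So $t$ is transcendental over $L$, and $v_1$ and
$v_2$ are the places $t=0$ and $t=\infty$.
\end{proof}

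\subsection{Dual complexes}

Let $X$ be smooth and projective. Let $\Delta$ have simple normal
crossing support and coefficients in $[0,1]$. By a stratum we mean $X$
or a connected component of an intersection of components of
$\lfloor\Delta\rfloor$.

\begin{cor}\label{cor-snc}
Assume that $-(K_X+\Delta)$ is nef.

1. All minimal strata are birational to each other. Let $r$ be their
dimension.

2. A stratum of dimension $r+1$ contains at most two minimal strata.

3. Any two minimal strata are joined by a chain of strata of dimension
$r+1$.
\end{cor}

\begin{proof}
By adjunction, each stratum carries a pair satisfying the same
hypotheses. We prove 1 and 3 by induction on the dimension. If
$\lfloor\Delta\rfloor$ is connected, apply the induction hypothesis to
its components, noting that two components which meet have a minimal
stratum in common. If it is disconnected, Theorem \ref{thm-conn} shows
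that it consists of two disjoint birational divisors.

In a stratum of dimension $r+1$, the minimal strata are disjoint
divisors and their union is the non-klt locus. So 2 also follows from
Theorem \ref{thm-conn}.
\end{proof}

\section{Frobenius splittings}

Let $X$ be a normal projective variety with a Frobenius splitting
$\varphi$. We call a sequence $X=Y_0\supset\dots\supset Y_r$ of
compatibly split subvarieties a regular flag if each $Y_i$ is a divisor
in $Y_{i-1}$ which meets the smooth locus of $Y_{i-1}$. The last
condition is automatic when $Y_{i-1}$ is normal.

\begin{cor}\label{cor-split}
Let two regular flags end at minimal compatibly split subvarieties $Y$
and $Y'$. Then they have the same length, and there is a birational map
$Y\dashrightarrow Y'$ which matches the induced splittings.
\end{cor}

\begin{proof}
On $k(X)$ we can write $\varphi(f)=\phi_\eta(hf)$. The form
$\theta=h^{-1}\eta^{p-1}$ depends only on $\varphi$, and
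$\Delta=-\dv\theta/(p-1)$ is effective (see \cite[Section 1.3]{BK}). For
every valuation we have $A_\theta=\frac p{p-1}[\varphi]$. This is
nonnegative because $\varphi(1)=1$. So $(X,\Delta)$ is log canonical.

Let $t$ consist of a uniformiser along $Y_1$ and of lifts of a $p$-basis
of $k(Y_1)$, and take $\eta=\dlog t$. Log canonicity gives
$\ord_{Y_1}h\le0$. Since $\varphi(h^{-1})=1$ and $Y_1$ is compatibly
split, $h^{-1}$ does not vanish along $Y_1$. So $h$ is a unit. Thus
$Y_1$ gives a log canonical place, and the residue of $\theta$ is the
form of the induced splitting. The same holds at each step of the flag.

A log canonical place $v$ of $k(Y)$ has $[\varphi]=0$. So $\varphi$
preserves the condition $v>0$, and the centre of $v$ is a proper
compatibly split subvariety of $Y$. As $Y$ is minimal, there is no such
place. Hence $k(Y)$ and $k(Y')$ are sources, and Theorem
\ref{thm-source} identifies their splittings up to a scalar. This scalar
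is $1$, since both splittings send $1$ to $1$.
\end{proof}

In particular, if one regular flag ends at a point, so does every
regular flag ending at a minimal split subvariety. In Theorem
\ref{thm-conn}, however, the non-klt locus cannot be replaced by the
union of all proper compatibly split subvarieties.

\begin{example}
Let $A$ be an ordinary abelian surface in characteristic $2$ and let
$X=A/\{\pm1\}$. The unique splitting of $A$ descends to $X$. Its divisor
is zero, so no proper compatibly split subvariety meets the smooth locus
of $X$. The splitting commutes with the trace, so the image of $\cO_A$
under the trace is a compatibly split ideal of $\cO_X$. Its zero set is
the image of the fixed points of $-1$. The proper compatibly split
subvarieties of $X$ are therefore four distinct points.
\end{example}

\end{document}
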